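\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\Z{\mathbb Z}
\def\K{\mathbf k}
\def\w{\mathcal W}
\def\cc{\mathcal C}
\def\dd{\mathcal D}
\def\ee{\mathcal E}
\def\rr{\mathcal R}
\def\oo{\mathcal O}
\def\wt{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loc}{loc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $Q$ be a closed oriented manifold of dimension at least four whose fundamental group is not virtually free. We prove that every Weinstein filling of the cosphere bundle $S^*Q$ has the same derived wrapped Fukaya category over $\mathbb F_2$ as $T^*Q$, and the same homology with all local coefficients. If $\chi(Q)=0$, for instance if $\dim Q$ is odd, the interior of the filling is diffeomorphic to $T^*Q$. No condition is placed on the higher homotopy groups of $Q$. The proof rests on an algebraization theorem for the categorical formal completion along a stop: the cotangent fiber defines an object of the completion for every filling, and this object extends over the interior.
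\end{abstract}

\title[Algebraization at infinity and fillings of cosphere bundles]{Algebraization at infinity and Weinstein fillings of cosphere bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper shows that, for a large class of cosphere bundles, the Fukaya category of a Weinstein filling can be reconstructed from its formal neighborhood at infinity, and draws the consequences for the topology of the filling.

We start from the work of Gao \cite{Gao}. To a Liouville manifold $X$ with a stop $F$ he associates a negatively wrapped Fukaya category $\mathcal N(X,F)$, and for full stops he identifies it with Efimov's formal completion \cite{Ef1} of the partially wrapped category $\w(X,F)$. Similarly, Ganatra, Gao and Venkatesh \cite{GGV} identify the Rabinowitz Fukaya category $\mathcal{RW}(X)$ with the formal punctured neighborhood of infinity \cite{Ef2} of $\w(X)$. These theorems compute the structure at infinity from the category of the whole manifold. They leave open whether that structure depends only on the contact boundary (compare \cite{PS}), and whether it determines the interior. For a cosphere bundle, the second question is a categorical form of the classical problem of deciding whether the disk cotangent bundle is the only Stein filling.

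Throughout, $Q$ is a closed connected oriented manifold of dimension $n\ge4$, $\pi=\pi_1(Q)$, and $Y=S^*Q$ carries its standard contact structure. A \emph{Weinstein filling} is a Weinstein domain $W$ with a contactomorphism $\partial W\cong Y$; Stein fillings are examples. Fukaya categories have coefficients in $\K=\mathbb F_2$. They are $\Z$-graded, using the unique extension to $W$ of the standard grading structure along $Y$. By \cite{GP}, the domain $D^*Q$ is deformation equivalent to the total space of a Lefschetz fibration with Weinstein fiber $F$. We fix one. Then $F\subset Y$ is a stop for every filling.

\begin{thm}\label{thm:main}
Suppose that $\pi$ is not virtually free, and let $W$ be any Weinstein filling of $S^*Q$.
\begin{enumerate}[label=(\roman*)]
\item There is a quasi-equivalence $\perf\w(W,F)\simeq\perf\w(T^*Q,F)$ which takes each linking disk of the stop to itself.
\item There are quasi-equivalences $\perf\w(W)\simeq\perf\w(T^*Q)\simeq\perf C_{-*}(\Omega Q;\K)$.
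\end{enumerate}
\end{thm}

Combining this with the two comparison theorems above answers the first question for these manifolds.

\begin{cor}\label{cor:infinity}
Under the same hypotheses, the categories $\mathcal N(W,F)$ and $\mathcal{RW}(W)$ are independent of the filling $W$ up to Morita equivalence.
\end{cor}

The equivalence of Theorem \ref{thm:main} lifts to universal covers, where it controls the topology of $W$.

\begin{thm}\label{thm:top}
Suppose that $\pi$ is not virtually free, and let $W$ be any Weinstein filling of $S^*Q$.
\begin{enumerate}[label=(\roman*)]
\item The universal covers of $W$ and $Q$ are homotopy equivalent, and $H_*(W;M)\cong H_*(Q;M)$ for every $\Z[\pi]$-module $M$.
\item If $\chi(Q)=0$, or if $\pi_{n-1}(Q)$ has no nonzero $\pi$-invariant element, then $W$ is homotopy equivalent to $Q$.
\item If $\chi(Q)=0$, then $W$ is obtained from $D^*Q$ by attaching an $h$-cobordism. Hence the interior of $W$ is diffeomorphic to $T^*Q$, and $W$ is diffeomorphic to $D^*Q$ if $\mathrm{Wh}(\pi)=0$.
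\end{enumerate}
\end{thm}

The hypothesis on $\pi$ holds for every aspherical manifold, and for $M\times T^2$ and $M\# T^n$ with $M$ arbitrary. Finite groups count as virtually free, so simply connected manifolds are not covered. We also do not treat $n=3$, Liouville fillings which are not Weinstein, or the symplectomorphism type of $W$.

\subsection{Earlier work on fillings}

For surfaces the problem has been studied by four-dimensional methods; see \cite{We,SV,LMY}. In higher dimensions, uniqueness up to diffeomorphism is known for tori \cite{BGM,GKZ}, for certain products of spheres and unitary groups with circles \cite{GKZ}, and for odd-dimensional spheres \cite{KO,BSZ}. The closest earlier work is that of Geiges, Kwon and Zehmisch \cite{GKZ}. They also determine the homology of Stein fillings when $Q$ has a Lagrangian embedding in a subcritical Stein manifold, and the homotopy type for some products $M\times S^1$. These results often apply to all symplectically aspherical fillings, but they require holomorphic curves which sweep out the filling. Zhou's Floer-theoretic approach \cite{Zh1} similarly uses vanishing of twisted symplectic cohomology or a dilation; see \cite{Zh2} for recent work with Rabinowitz Floer homology. Theorem \ref{thm:top} needs no such input, and applies for example to hyperbolic manifolds.

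\subsection{Relation with algebraization}

Under mirror symmetry the completion along a stop corresponds to the formal neighborhood of a divisor \cite{Gao}. Recovering a variety from such a neighborhood is the subject of Grothendieck's Lefschetz theory, whose main step is to algebraize formal vector bundles. Our proof has the same shape.

A neck-stretching argument shows that the category $\dd$ of linking disks does not depend on the filling. A cotangent fiber of $T^*Q$ is a $\dd$-module, so it is a formal object for $W$ as well, although we do not know that the cosphere fiber bounds a Lagrangian in $W$. To algebraize it we pass to the universal cover and slide the fiber to infinity along a ray. The limit is a module over the wrapped category of the filling. One obstruction class stands between this module and an extension of the fiber supported near the ray. A second ray, parallel to the first but far from it, shows that the obstruction group depends only on $\dd$, and in $T^*Q$ this group vanishes for degree reasons. The extension is unique, so it is supported near both rays, hence on a finite set. It is therefore a perfect module. The hypothesis on $\pi$ is used only to find the two rays.

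\subsection*{Overview of paper}
In \S\ref{sec:algebra} we prove the algebraization theorem for categories graded by a group. In \S\ref{sec:fukaya} we collect the facts we need about Fukaya categories and show that $\dd$ is independent of the filling. In \S\ref{sec:equivalence} we prove the results stated above. Appendix \ref{app:rays} constructs the rays.

\section{Algebraization in the categorical formal completion}\label{sec:algebra}

\subsection{Algebraic preliminaries}

We replace $A_\infty$-categories by dg categories through the Yoneda embedding. All functors, limits and colimits are derived; $\Hom$ denotes a complex and $\Hom^i$ its cohomology. Let $\pi$ be a group with a finite symmetric generating set $\Sigma$ and word metric $\dist(g,h)=|g^{-1}h|$. Write $N_r(\Omega)$ for the $r$-neighborhood of $\Omega\subset\pi$.

A \emph{$\pi$-graded category} is a dg category $\cc$ with finitely many objects and decompositions $\cc(E,E')=\bigoplus_g\cc(E,E')_g$ compatible with composition. Its covering category $\wt\cc$ has objects $gE$ and morphisms $\wt\cc(gE,hE')=\cc(E,E')_{g^{-1}h}$. Let $\Mod\cc$ be the category of graded right $\cc$-modules, that is, of $\wt\cc$-modules. It carries an action of $\pi$. We identify objects with their Yoneda modules and write $\Mod^c\cc$ for the compact graded modules. The notation $\perf\cc$ refers to ungraded modules, as do the words smooth and proper.

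Let $U$ be the functor forgetting the grading. For graded modules or bimodules, taking the degree-preserving component of a map exhibits
\begin{equation}\label{eq:retract}
\Hom(M,N)\quad\text{as a natural retract of}\quad\Hom(UM,UN).
\end{equation}
If $M$ is a compact module, then $\Hom(UM,UN)=\bigoplus_g\Hom(gM,N)$.

The \emph{support} of $M\in\Mod\cc$ is the set of $g\in\pi$ such that $M(gE)$ is not acyclic for some $E\in\cc$. Thus $\supp(gM)=g\supp M$. We call $M$ \emph{locally finite} if each $M(gE)$ has finite-dimensional total cohomology.

\begin{lem}\label{lem:local}
Let $\cc$ be smooth and proper.
\begin{enumerate}[label=(\roman*)]
\item A graded module is compact if and only if it is locally finite with finite support.
\item There is a constant $c$ such that $\Hom(M,N)=0$ whenever $\dist(\supp M,\supp N)>c$.
\end{enumerate}
\end{lem}
\begin{proof}
By smoothness and \eqref{eq:retract}, the diagonal is compact as a graded bimodule. So it is a retract of a finite extension of shifted free graded bimodules. Tensoring with $M$, we see that every $M$ is a retract of a finite extension of shifts of modules
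\[
\bigoplus_{g\in\pi}M(gE)\otimes_\K ghE',
\]
where $(E,E',h)$ runs through a finite list independent of $M$. These modules are compact if $M$ is locally finite with finite support. The converse in (i) is properness. Maps from the displayed module to $N$ are given by $\prod_g\Hom_\K(M(gE),N(ghE'))$, so (ii) holds with $c=\max|h|$.
\end{proof}

\subsection{The categorical formal completion}

Let $\dd\subset\cc$ be a full subcategory. Restriction $j^*:\Mod\cc\to\Mod\dd$ has a fully faithful left adjoint $j_!$, by which we regard $\Mod\dd$ as a subcategory of $\Mod\cc$. There is an exact triangle
\begin{equation}\label{eq:loc}
j_!j^*M\to M\to\loc M,\qquad j^*\loc M=0.
\end{equation}
For compact $E$ and any $N\in\Mod\dd$ we have
\begin{equation}\label{eq:tensor}
\Hom(E,j_!N)=N\otimes_{\wt\dd}\Hom(E,-)|_{\wt\dd}.
\end{equation}
The \emph{formal completion} of $\cc$ along $\dd$ has the objects of $\cc$, with morphisms computed in $\Mod\dd$ after applying $j^*$ \cite{Ef1}, \cite[\S2.2]{Gao}. The following gluing lemma, of Beauville--Laszlo type, says when a category can be recovered from its completion.

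\begin{lem}\label{lem:glue}
Let $K\in\Mod^c\cc$. Suppose that for all $g\in\pi$ and $d\in\wt\dd$:
\begin{enumerate}[label=(\alph*)]
\item $\Hom(\loc K,d)=0$;
\item $\Hom^i(\loc K,gK)=0$ for $i\le1$;
\item $\Hom^i(gK,\loc K)=0$ for $i>0$.
\end{enumerate}
Then the $\pi$-graded category $\ee$ formed by $\dd$ and $K$ is determined, up to a quasi-equivalence fixing $\dd$, by $\dd$ and the module $j^*K$.
\end{lem}
\begin{proof}
The completion $\widehat\ee$ of $\ee$ along $\dd$, and the dg quotient $\rr=\widehat\ee/\dd$, depend only on $\dd$ and $j^*K$. Consider the square
\[
\begin{tikzcd}
\ee\arrow[r]\arrow[d]&\widehat\ee\arrow[d]\\
\ee/\dd\arrow[r]&\rr .
\end{tikzcd}
\]
By \eqref{eq:loc}, the fiber of the top arrow on morphisms from $E$ to $E'$ is $\Hom(\loc E,E')$. By (a) it vanishes if $E$ or $E'$ lies in $\wt\dd$. The fibers of the two vertical arrows are therefore the same complex $\Hom(-,E')\otimes_{\wt\dd}\Hom(E,-)$, and the square is homotopy cartesian on morphism complexes.

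By (b), the bottom arrow is then an isomorphism on $H^i$ for $i\le0$. Morphisms in $\ee/\dd$ are $\Hom(E,\loc E')$, which by (c) has no cohomology in positive degrees. Hence $\ee/\dd\simeq\tau_{\le0}\rr$ over $\rr$, and
\[
\ee\simeq\widehat\ee\times_\rr\tau_{\le0}\rr .\qedhere
\]
\end{proof}

We can now state the algebraization theorem. In the application, $\cc_0$ comes from $T^*Q$, $\cc$ comes from $W$, and $P$ is a cotangent fiber.

\begin{thm}\label{thm:alg}
Let $\pi$ be finitely presented and not virtually free. Let $\cc$ and $\cc_0$ be smooth and proper $\pi$-graded categories over $\K=\mathbb F_2$ with a common full subcategory $\dd$. Let $P\in\cc_0$ and $L=\loc P\in\Mod\cc_0$. Assume:
\begin{enumerate}[label=(H\arabic*)]
\item $gL\cong L$ for all $g\in\pi$, $\Hom^0(P,L)=\K$, and $\Hom^i(P,L)=0$ for $i>0$;
\item $\Hom(L,d)=0$ for all $d\in\wt\dd$, and $\Hom^i(L,P)=0$ for $i\le2$.
\end{enumerate}
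Then there is $K\in\Mod^c\cc$ such that the $\pi$-graded categories formed by $\dd$ and $K$, and by $\dd$ and $P$, are quasi-equivalent by an equivalence fixing $\dd$.
\end{thm}

The proof occupies the rest of this section. We use the generating set $\Sigma$ of Lemma \ref{lem:rays}, and a constant $c$ for which Lemma \ref{lem:local} holds in both $\cc$ and $\cc_0$. For $G\in\Mod\cc_0$ put
\[
G^\flat=j_!j^*G\in\Mod\cc,
\]
where we restrict from $\cc_0$ and induce to $\cc$. This functor is exact and equivariant, preserves sums, and is the identity on $\Mod\dd$.

\subsection{Modules attached to rays}

For $\Omega\subset\pi$, let $\dd_\Omega$ be the localizing subcategory generated by the objects $gd$ with $g\in\Omega$ and $d\in\dd$. Its objects are supported within a fixed distance of $\Omega$, whether viewed over $\cc$ or over $\cc_0$.

The Verdier quotient $\Mod^c\cc_0/\Mod^c\dd$ embeds fully faithfully by $\loc$ \cite{Ne}. By (H1), all the objects $gP$ become isomorphic in it, and they have no automorphism other than the identity. For each $s\in\Sigma$ choose maps of compact modules
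\begin{equation}\label{eq:roof}
P\to V_s\leftarrow sP
\end{equation}
whose cones lie in $\Mod^c\dd$. Fix $r$ so large that $P$ and all $V_s$ are supported in $N_r(1)$, and that these cones lie in $\dd_{N_r(1)}$ and are supported in $N_r(1)$ over both $\cc$ and $\cc_0$.

A \emph{ray} is a sequence $x=(x_0=1,x_1,\dots)$ in $\pi$ which eventually leaves every finite set and has $s_i=x_i^{-1}x_{i+1}\in\Sigma$. Write $x_{\ge m}$ for its tail. Define $Z_m\in\Mod\cc_0$ as the colimit of the zigzag
\[
x_mP\to x_mV_{s_m}\leftarrow x_{m+1}P\to x_{m+1}V_{s_{m+1}}\leftarrow\cdots .
\]
It is supported in $N_r(x_{\ge m})$. The cone of the natural map $Z_{m+1}\to Z_m$ is $x_m\cone(s_mP\to V_{s_m})$. The cone $X_m$ of $x_mP\to Z_m$ has an exhaustive increasing filtration with graded pieces $x_i\cone(P\to V_{s_i})$, $i\ge m$. Set
\[
\Phi_x=\lim_m Z_m^\flat\in\Mod\cc .
\]
We obtain exact triangles
\begin{equation}\label{eq:triangles}
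(x_mP)^\flat\to Z_m^\flat\to X_m^\flat,\qquad
\Phi_x\to Z_m^\flat\to T_m,
\end{equation}
where $T_m=\lim_l\cone(Z_l\to Z_m)^\flat$.

\begin{lem}\label{lem:support}
The modules $X_m^\flat$ and $T_m$ are locally finite and supported in $N_r(x_{\ge m})$. Moreover $j^*\Phi_x=0$, so $j^*T_m\cong j^*Z_m$.
\end{lem}
\begin{proof}
Both modules are built, by a colimit and a limit respectively, from a sequence of compact modules indexed by $i\ge m$, the $i$-th being supported in $N_r(x_i)$. On a given object of $\wt\cc$ only finitely many of these are nonzero. This proves the first statement. Next, $j^*\Phi_x=\lim j^*Z_m$, and on a given object of $\wt\dd$ this tower is eventually zero.
\end{proof}

The main property of $\Phi_x$ is that maps out of it, to modules away from the ray, can be computed in $\cc_0$.

\begin{lem}\label{lem:compare}
Let $M\in\Mod\cc$ and $G\in\Mod\cc_0$ satisfy $j^*M\cong j^*G$. Suppose that, for some $m$, both supports have distance greater than $c+r$ from $x_{\ge m}$. Then
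\[
\Hom^i(\Phi_x,M)\cong\Hom^{i+1}(L,G).
\]
\end{lem}
\begin{proof}
By Lemmas \ref{lem:local} and \ref{lem:support}, there are no maps from $T_m$ or $X_m^\flat$ to $M$. So \eqref{eq:triangles} and adjunction give
\[
\Hom(\Phi_x,M)\cong\Hom((x_mP)^\flat,M)=\Hom(j^*x_mP,j^*M)\cong\Hom(j^*x_mP,j^*G).
\]
Now apply \eqref{eq:loc} to $x_mP$ in $\Mod\cc_0$. Since $\Hom(x_mP,G)=0$ by Lemma \ref{lem:local} and $\loc(x_mP)\cong L$, the last complex is $\Hom(L[-1],G)$.
\end{proof}

Say that a ray $x'$ is \emph{parallel} to $x$ if there is a sequence of indices $a(i)\to\infty$ for which $|a(i+1)-a(i)|$ and $\dist(x'_i,x_{a(i)})$ are bounded. Objects attached to $x'$ will carry a prime.

\begin{lem}\label{lem:parallel}
If $x'$ is parallel to $x$, then $\Phi_{x'}\cong\Phi_x$.
\end{lem}
\begin{proof}
Let $\ell_\Omega$ be the Bousfield localization of $\Mod\cc_0$ which kills $\dd_\Omega$. An edge path $\gamma$ from $g$ to $h$ in the Cayley graph gives an isomorphism $\ell_\Omega(gP)\cong\ell_\Omega(hP)$ whenever $\Omega\supset N_r(\gamma)$, by composing translates of \eqref{eq:roof} and their inverses.

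Join $x'_i$ to $x_{a(i)}$ by a geodesic $\gamma_i$. Then $\gamma_i$, $\gamma_{i+1}$, an edge of $x'$ and a segment of $x$ form a loop of bounded length. Its automorphism is the identity in $\Mod^c\cc_0/\Mod^c\dd$. An equality in a Verdier quotient involves only finitely many objects of the subcategory, and up to translation there are only finitely many such loops. So there is $R\ge r$ such that, for every $i$, the automorphism of the $i$-th loop is defined and equal to the identity as soon as $\Omega\supset N_R(x'_i)$.

Put $b(m)=\min_{i\ge m}a(i)$, $\Omega_m=N_R(x_{\ge b(m)}\cup x'_{\ge m})$ and $\ell_m=\ell_{\Omega_m}$. The sets $\Omega_m$ decrease and have empty intersection. The natural maps $\ell_{m+1}\to\ell_m$ make $\ell_mZ'_m$ and $\ell_mZ_{b(m)}$ into towers. The paths $\gamma_m$ give isomorphisms
\[
\ell_mZ'_m\cong\ell_m(x'_mP)\cong\ell_m(x_{a(m)}P)\cong\ell_mZ_{b(m)}.
\]
They commute up to homotopy with the transition maps, because the $m$-th square differs from a commutative one by the automorphism of the $m$-th loop. So the limits of the two towers are isomorphic after applying $\flat$.

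The cones of $Z'_m\to\ell_mZ'_m$ and $Z_{b(m)}\to\ell_mZ_{b(m)}$ lie in $\dd_{\Omega_m}$. Hence they vanish on any given object of $\wt\cc$ for large $m$, and the two limits are $\Phi_{x'}$ and $\Phi_x$.
\end{proof}

\subsection{Proof of the algebraization theorem}

By Lemma \ref{lem:rays} there are a ray $x$ and a parallel ray $x'$ having tails at distance greater than $c+2r$ from each other. Since rays leave every finite set, a sufficiently late tail of either one has distance greater than $c+2r$ from the whole of the other.

\begin{prop}\label{prop:K}
There is an exact triangle $\Phi_x\to P^\flat\to K$ with $K$ compact. In particular $j^*K\cong j^*P$ and $\loc K\cong\Phi_x[1]$.
\end{prop}
\begin{proof}
In $\Mod\cc_0$ we have $\lim Z_l=0$, so $Z_0=\lim_l\cone(Z_l\to Z_0)$ is a limit of objects of $\Mod^c\dd$. By (H2), $\Hom(L,Z_0)=0$, and therefore $\Hom^i(L,X_0)\cong\Hom^{i+1}(L,P)$. Apply Lemma \ref{lem:compare} to the ray $x'$ and to the pairs $(T_0,Z_0)$ and $(X_0^\flat,X_0)$ attached to $x$. For $\Phi=\Phi_{x'}$ it gives
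\begin{equation}\label{eq:vanish}
\Hom(\Phi,T_0)=0,\qquad
\Hom^i(\Phi,X_0^\flat)\cong\Hom^{i+2}(L,P)=0\quad(i\le0).
\end{equation}
By Lemma \ref{lem:parallel}, \eqref{eq:vanish} holds for $\Phi=\Phi_x$ as well. For either choice of $\Phi$, the triangles \eqref{eq:triangles} now give bijections
\[
\Hom^0(\Phi,\Phi_x)\xrightarrow{\ \sim\ }\Hom^0(\Phi,Z_0^\flat)\xleftarrow{\ \sim\ }\Hom^0(\Phi,P^\flat).
\]
Thus $\Phi_x\to Z_0^\flat$ lifts to a map $\sigma:\Phi_x\to P^\flat$, and every map from $\Phi_x$ or $\Phi_{x'}$ to $P^\flat$ factors uniquely through $\sigma$. Exchanging the two rays, we get $\sigma':\Phi_{x'}\to P^\flat$ with the same property. Hence $\sigma$ and $\sigma'$ differ by an isomorphism, and $K=\cone\sigma$ is isomorphic to $\cone\sigma'$.

The octahedral axiom gives a triangle $K\to T_0\to X_0^\flat$. By Lemma \ref{lem:support}, $K$ is locally finite and supported in $N_r(x)$. In the same way it is supported in $N_r(x')$. The intersection of these two sets is finite, so $K$ is compact by Lemma \ref{lem:local}. The last assertion follows from $j^*\Phi_x=0$.
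\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
The object $P$ satisfies the conditions of Lemma \ref{lem:glue} in $\cc_0$, by (H1) and (H2). Since $j^*K\cong j^*P$, it suffices to verify these conditions for $K$.

The modules $d$, $gK$ and $gP$ have finite support, so Lemma \ref{lem:compare} gives
\[
\Hom^i(\loc K,d)\cong\Hom^i(L,d),\qquad\Hom^i(\loc K,gK)\cong\Hom^i(L,gP).
\]
This proves (a) and (b). By (a) and \eqref{eq:loc}, the left $\wt\dd$-modules $\Hom(gK,-)$ and $\Hom(gP,-)$ are both isomorphic to $\Hom(gj^*P,-)$. For fixed $g$ and large $m$ we therefore have
\begin{align*}
\Hom_\cc(gK,\Phi_x)&\cong\Hom_\cc(gK,(x_mP)^\flat)\\
&\cong\Hom_{\cc_0}(gP,j_!j^*x_mP)\cong\Hom_{\cc_0}(gP,L[-1]).
\end{align*}
The first isomorphism uses \eqref{eq:triangles} and Lemma \ref{lem:local}, the second uses \eqref{eq:tensor}, and the third uses \eqref{eq:loc} and $\Hom(gP,x_mP)=0$. So $\Hom(gK,\loc K)\cong\Hom(gP,L)$, and (c) follows from (H1).
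\end{proof}

\section{Fukaya categories of fillings}\label{sec:fukaya}

\subsection{Gradings}

Let $W$ be a Weinstein filling of $Y$, and write $W_0=D^*Q$. Turning the handle decomposition upside down, $W$ is built from $Y$ by attaching cells of dimension at least $n$. Hence $\pi_1(W)=\pi_1(Y)=\pi$. For the same reason, the trivialization of the canonical bundle along $Y$ determined by the vertical polarization and the orientation of $Q$ extends over $W$, uniquely up to homotopy. Graded Lagrangians are then oriented.

All Lagrangians below are disks, and we fix a lift of each to the universal cover $\wt W$. An intersection point of $E$ and $E'$ is given the label $g$ if it lifts to $\wt E\cap g\wt E'$. Holomorphic polygons lift to $\wt W$ and continuation elements are homogeneous. So any finite collection of disks spans a $\pi$-graded subcategory of $\w(W,F)$.

\subsection{Some structural results}

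After a generic perturbation, the cocores of $W$ and of $F$ are properly embedded, and those of $W$ avoid the core of $F$ at infinity. There is one linking disk for each critical handle of $F$. We use the following four theorems.

\begin{thm}[Ganatra--Pardon--Shende]\label{thm:gps}
The category $\w(W,F)$ is generated by the cocores and the linking disks, it is smooth, and its quotient by the linking disks is $\w(W)$ \cite[Theorem 1.13, Corollary 1.19, Theorem 1.20]{GPS2}. It is proper, because $F$ is a page of an open book of $Y$ \cite[Lemma 3.44]{GPS1}. For $W=W_0$ the Lefschetz thimbles form a full exceptional collection \cite[Corollary 1.17]{GPS2}.
\end{thm}

\begin{thm}[Abouzaid \cite{Ab1,Ab2}]\label{thm:abouzaid}
A cotangent fiber generates $\w(T^*Q)$. Its endomorphism algebra is $C_{-*}(\Omega Q;\K)$, compatibly with the decomposition by homotopy classes of loops.
\end{thm}

\begin{thm}[Kuo--Li {\cite[\S1.2]{KL}}]\label{thm:kuoli}
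The Orlov functor $\w(F)\to\w(T^*Q,F)$ has a relative smooth Calabi--Yau structure of dimension $n$. In particular, if $S$ is the Serre functor of $\perf\w(T^*Q,F)$, then $S^{-1}G$ and $G[-n]$ become isomorphic modulo the linking disks, for every object $G$.
\end{thm}

\begin{thm}[Ganatra {\cite[Main Theorem (1$'$)]{Ga}}]\label{thm:ganatra}
Every quotient of the wrapped Fukaya category of a Weinstein manifold of positive dimension, and more generally every category receiving a homological epimorphism from it, is either zero or not proper.
\end{thm}

Let $\cc\subset\w(W,F)$ be the $\pi$-graded category of cocores and linking disks. Let $\cc_0\subset\w(W_0,F)$ consist of the thimbles, the linking disks, and a cotangent fiber $P$, perturbed so as to avoid the core of $F$ at infinity. Both categories are smooth and proper.

\begin{lem}\label{lem:model}
The object $P\in\cc_0$ satisfies (H1) and (H2) with respect to the linking disks. Together with them it split-generates $\cc_0$.
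\end{lem}
\begin{proof}
By stop removal and Theorem \ref{thm:abouzaid}, the graded algebra $\bigoplus_g\Hom^*(gP,L)$ is $H_{-*}(\Omega Q;\K)$. It vanishes in positive degrees and equals $\K[\pi]$ in degree zero. This gives (H1). The same two theorems give split-generation.

For perfect $G$, Serre duality and Theorem \ref{thm:kuoli} give
\[
\Hom(UL,G)\cong\Hom(S^{-1}G,UL)^\vee\cong\Hom(G,UL)^\vee[-n].
\]
This is zero if $G$ is a linking disk, and lies in degrees at least $n$ if $G=UP$. Now \eqref{eq:retract} gives (H2).
\end{proof}

\subsection{The category of linking disks}

Let $\dd(W)\subset\cc$ be the subcategory of linking disks. The index argument in the next proof is the usual one for showing that an invariant is independent of the filling \cite{BO,CO,La,Zh1}.

\begin{prop}\label{prop:D}
There is a quasi-equivalence of $\pi$-graded categories $\dd(W)\simeq\dd(W_0)$ which is the identity on objects.
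\end{prop}
\begin{proof}
Choose a metric on $Q$ whose closed geodesics are nondegenerate, and use the associated contact form on $Y$. The completions of $W$ and $W_0$ both contain the symplectization $Y\times(0,\infty)$, with radial coordinate $\rho$. Place the linking disks in $\{\rho>2\}$. For each linking disk $d$ choose a cofinal wrapping sequence
\[
d=d^{(0)}\rightsquigarrow d^{(1)}\rightsquigarrow\cdots
\]
in this region, all the Lagrangians being in general position. By subdividing we arrange that each step is a small positive pushoff. Then $HF^*(d^{(i+1)},d^{(i)})=\K$, and the continuation element is its only nonzero element.

Let $\oo(W)$ be the directed $A_\infty$-category on these Lagrangians, with Floer complexes as morphisms from larger to smaller upper index. Its localization at the continuation elements is $\dd(W)$ \cite[\S3]{GPS1}. Let $\oo_m(W)$ be the finite subcategory with upper indices at most $m$. Its quasi-isomorphism type is independent of the almost complex structures.

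\emph{Step 1: $\oo_m(W)\simeq\oo_m(W_0)$.} Use almost complex structures which agree for the two fillings on $\{\rho\ge1/2\}$, are of contact type and independent of the domain on $\{1/2\le\rho\le3/2\}$, and are generic and domain-dependent on $\{\rho>3/2\}$. Every polygon meets the last region. So we may assume regularity for a sequence of neck lengths at $\rho=1$ tending to infinity, and also for polygons in the symplectization with negative interior punctures.

We claim that for a long enough neck no rigid polygon reaches $\{\rho\le1/2\}$. Otherwise, since there are finitely many possible corners, we find a sequence of such polygons with fixed corners and hence fixed energy. By SFT compactness \cite{BEHWZ} a subsequence converges to a building. Its top level is a possibly broken polygon in the symplectization, with negative punctures at Reeb orbits $\gamma_1,\dots,\gamma_k$, where $k\ge1$. Stokes' theorem and exactness rule out disk or sphere bubbles in that level, with or without negative punctures. The virtual dimensions of its components add up to at most
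\[
-\sum_{i=1}^k\bigl(\mathrm{CZ}(\gamma_i)+n-3\bigr).
\]
In our trivialization $\mathrm{CZ}(\gamma_i)$ is the Morse index of a closed geodesic, so it is nonnegative. Since $n\ge4$, some component has negative dimension, contradicting regularity. This proves the claim. For such a neck, $\oo_m(W)$ and $\oo_m(W_0)$ count the same polygons and are equal as $\pi$-graded categories.

\emph{Step 2: passage to the limit.} Fix $\pi$-graded minimal models of $\oo(W)$ and $\oo(W_0)$. Let $I_m$ be the set of strictly unital $\pi$-graded $A_\infty$-isomorphisms, fixing the objects, between their subcategories with upper indices at most $m$. This set is nonempty by Step 1. It is finite, because $\K$ is finite and the subcategories are directed and finite-dimensional. So the inverse limit of the $I_m$ under restriction is nonempty. An element of it is an isomorphism of the full minimal models. It preserves the continuation elements, each being the only nonzero element of its morphism space, and so it induces an equivalence of the localizations.
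\end{proof}

\section{The categorical equivalence and its consequences}\label{sec:equivalence}

From now on $\pi$ is not virtually free.

\subsection{The equivalence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:D} we may regard $\dd=\dd(W)$ as a common full subcategory of $\cc$ and $\cc_0$. Lemma \ref{lem:model} allows us to apply Theorem \ref{thm:alg}. Since $P$ and $\dd$ split-generate $\cc_0$, we get a fully faithful functor
\[
\perf\cc_0\to\perf\cc
\]
which fixes $\dd$ and sends $P$ to $UK$.

As $\cc_0$ is smooth and $\cc$ is proper, restriction takes perfect $\cc$-modules to perfect $\cc_0$-modules. So the functor has a right adjoint, and $\perf\cc/\perf\cc_0$ is equivalent to the orthogonal complement of $\perf\cc_0$, which is proper. On the other hand, by stop removal it is, up to summands, the quotient of $\perf\w(W)$ by the object $UK$. By Theorem \ref{thm:ganatra} it is zero. This proves (i). Taking the quotient by $\dd$ and using Theorem \ref{thm:abouzaid} gives (ii).
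\end{proof}

A graded module right orthogonal to all $gK$ and to $\wt\dd$ has underlying module right orthogonal to $UK$ and $\dd$, so it is zero. Thus the proof also gives a $\pi$-equivariant equivalence
\begin{equation}\label{eq:graded}
\Mod^c\cc\simeq\Mod^c\cc_0
\end{equation}
fixing the lifts of the linking disks.

\begin{proof}[Proof of Corollary \ref{cor:infinity}]
Weinstein manifolds are non-degenerate, and $F$ is a full stop satisfying stop removal. Under these hypotheses, \cite[Theorem 1.1]{Gao} identifies $\mathcal N(W,F)$ with the formal completion of $\w(W,F)$ along the linking disks, and \cite[Theorem 1.1]{GGV} identifies $\mathcal{RW}(W)$ with the formal punctured neighborhood of infinity of $\w(W)$. Both constructions are Morita invariant, so Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The Euler form}

Write $Y=Y_+\cup Y_-$ as a union of two thickened pages, with $Y_+$ a neighborhood of the stop. Tildes denote preimages in $\wt W$, and homology has integer coefficients. Put
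\[
H=H_n(\wt W,\wt Y_-),\qquad\partial:H\to H_{n-1}(\wt Y_-),
\]
and let $H_0$ be the same group for $W_0$. We record four facts valid for every Weinstein filling.

\begin{enumerate}[label=(\arabic*)]
\item The pairs $(W,Y_\pm)$ have relative homotopy dimension at most $n$, since $F$ has homotopy dimension at most $n-1$. By Poincar\'e--Lefschetz duality, $H_*(\wt W,\wt Y_\pm)$ is concentrated in degree $n$, where the two groups are finitely generated projective $\Z[\pi]$-modules, dual under the intersection pairing.

\item Turning the pages through a half turn in the Reeb direction gives an isomorphism $w:H\to H_n(\wt W,\wt Y_+)$. By (1), the form $\langle u,v\rangle=w(u)\cdot v$ is unimodular. That is, $u\mapsto\langle u,-\rangle$ identifies $H$ with the group of homomorphisms $f:H\to\Z$ such that, for each $v$, $f(gv)=0$ for almost all $g$. Morphisms from $E$ to $E'$ are computed by wrapping $\partial E$ through the pages, past $\partial E'$ and up to $Y_+$. Hence, after adjusting the form by a universal sign,
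\[
\chi\Hom(E,E')=\langle[E],[E']\rangle\qquad\text{for lifts $E,E'$ of Lagrangian disks.}
\]

\item By excision and duality, $H_i(\wt Y,\wt Y_-)=H^{2n-1-i}(F;\Z[\pi])$. This vanishes for $i<n$, and for $i=n$ it is generated by the classes of the linking disks. So the quotient of $H$ by the linking disks is $H_n(\wt W,\wt Y)$, which is generated by the cocores. In particular the objects of $\wt\cc$ generate $H$.

\item The numbers $\langle u,[d]\rangle$, for $d\in\wt\dd$, are intersection numbers in $\wt Y$. Up to sign, they are the coefficients of the cycle $\partial u$ on the $(n-1)$-cells of the core of $\wt F$. So they determine $\partial u$, in a way independent of $W$.
\end{enumerate}

\begin{prop}\label{prop:H}
There is an isomorphism of $\Z[\pi]$-modules $H\cong H_0$ which fixes the classes of the linking disks and commutes with $\partial$.
\end{prop}
\begin{proof}
The lifts of the thimbles are a basis both of $K_0(\Mod^c\cc_0)$ and of $H_0$. By (2), this identifies the two groups together with their forms, and sends each linking disk to its homology class. Since $\wt Q$ is not compact, $H_n(\wt W_0)=0$, so $\partial$ is injective on $H_0$. By (4),
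\begin{equation}\label{eq:detect}
v\in H_0\ \text{ and }\ \langle v,[d]\rangle=0\ \text{ for all }d\in\wt\dd\quad\Longrightarrow\quad v=0.
\end{equation}

Let $A$ be the free abelian group on the objects of $\wt\cc$. By (3) it surjects onto $H$. The equivalence \eqref{eq:graded} gives an equivariant map $\varphi:A\to H_0$ which fixes the linking disks and satisfies $\langle\varphi(u),\varphi(v)\rangle=\langle[u],[v]\rangle$. If $[u]=0$ in $H$, then $\varphi(u)=0$ by \eqref{eq:detect}. So $\varphi$ descends to $H$, where it is injective by unimodularity.

Given $v\in H_0$, unimodularity provides $u\in H$ with $\langle u,-\rangle=\langle v,\varphi(-)\rangle$. Then $v=\varphi(u)$ by \eqref{eq:detect}, so $\varphi$ is surjective. It commutes with $\partial$ by (4).
\end{proof}

\subsection{The homotopy and diffeomorphism type}

\begin{proof}[Proof of Theorem \ref{thm:top}]
By (1), the $\Z[\pi]$-complex $C_*(\wt W)$ is the cone of a map to $C_*(\wt Y_-)$ from the module $H$ placed in degree $n-1$. Since $H$ is projective, this map is determined up to homotopy by $\partial$. Proposition \ref{prop:H} therefore gives $C_*(\wt W)\simeq C_*(\wt Q)$ over $\Z[\pi]$. This proves the homological part of (i), and shows that $H_i(\wt W)=0$ for $i\ge n$.

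Let $p:Y\to Q$ be the projection. By (3), $H_{n-1}(\wt Y_-)\to H_{n-1}(\wt Y)$ is onto. So Proposition \ref{prop:H} also shows that the surjections
\begin{equation}\label{eq:kernel}
H_{n-1}(\wt Y)\to H_{n-1}(\wt W),\qquad p_*:H_{n-1}(\wt Y)\to H_{n-1}(\wt Q)
\end{equation}
have the same kernel. In lower degrees both maps are isomorphisms. It follows that any map $\wt Q\to\wt W$ which agrees on the $(n-1)$-skeleton with a section of $p$ induces isomorphisms on homology, and hence is a homotopy equivalence. Such a map exists, because the open manifold $\wt Q$ has a nowhere vanishing covector field. This completes (i).

For (ii), it suffices to extend a section of $p$ over the $(n-1)$-skeleton of $Q$ to a map $Q\to W$. If $\chi(Q)=0$, we take a global section. In the other case we show that the fiber sphere $\Lambda$ is null-homotopic in $W$. This is enough, since the obstruction on each $n$-cell is a multiple of $\Lambda$.

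By the Hurewicz theorem, (3) and Proposition \ref{prop:H},
\[
\pi_n(W,Y)\cong H_n(\wt W,\wt Y)\cong H_n(\wt W_0,\wt Y)=\Z,
\]
with trivial action of $\pi$. The boundary $\lambda\in\pi_{n-1}(Y)$ of a generator is $\pi$-invariant, so $p_*\lambda=0$ by hypothesis. Thus $\lambda=m[\Lambda]$ for some integer $m$. The homology class of $\lambda$ generates the common kernel in \eqref{eq:kernel}. This kernel is infinite cyclic on $[\Lambda]$, since $\wt Y\to\wt Q$ has a section. Hence $m=\pm1$, and $\Lambda$ is null-homotopic in $W$.

For (iii) we follow the $h$-cobordism argument of \cite{BGZ,GKZ}. Push a section $Q\to Y$ into a collar of $Y$ in $W$. Its normal bundle is $T^*Q$, so it has a tubular neighborhood $N\cong D^*Q$, and $N\subset W$ is a homotopy equivalence by the above. Let $B$ be the closure of $W\setminus N$. Since $Q$ has codimension at least three, the inclusions of $\partial N$ and $Y$ in $B$ are isomorphisms on $\pi_1$. By excision $H_*(B,\partial N;\Z[\pi])=0$, and by duality the same holds for $(B,Y)$. So $B$ is an $h$-cobordism of dimension $2n\ge8$.

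If $\mathrm{Wh}(\pi)=0$, then $B$ is a product by the $s$-cobordism theorem. In general $B$ is invertible, and the usual infinite swindle gives $B\setminus Y\cong\partial N\times[0,\infty)$. Hence the interior of $W$ is diffeomorphic to $T^*Q$.
\end{proof}

\appendix

\section{Parallel rays}\label{app:rays}

\begin{lem}\label{lem:rays}
Let $\pi$ be finitely presented and not virtually free. Then $\pi$ has a finite symmetric generating set with the following property. For every $R$ there are a ray $x$ and a parallel ray $x'$ which have tails at distance greater than $R$ from each other.
\end{lem}
\begin{proof}
By Dunwoody's accessibility theorem \cite{Du}, $\pi$ is the fundamental group of a finite graph of groups with finite edge groups and with finitely presented vertex groups having at most one end. If all vertex groups were finite, $\pi$ would be virtually free. So $\pi$ has a finitely presented one-ended subgroup $\Gamma$. Choose generators of $\pi$ which include generators of $\Gamma$. Balls in $\pi$ are finite, so points sufficiently far apart in $\Gamma$ are more than $R$ apart in $\pi$. We may therefore assume that $\pi=\Gamma$.

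Let $l$ bound the lengths of the relators. Choose a bi-infinite geodesic through $1$ in the Cayley graph, and let $x$ be its positive half. The negative half eventually lies outside $N=N_{R+l}(x)$. Let $O$ be the infinite component of the complement of $N$ containing its tail. Both $O$ and its complement are connected. Let $\partial O$ be the set of vertices of $O$ adjacent to $N$; they have distance exactly $R+l+1$ from $x$. This set separates the infinite set $N$ from the rest of $O$, so it is infinite, as $\pi$ has one end.

Any two points of $\partial O$ are joined by a chain in $\partial O$ with steps of length at most $l$. This is a standard fact \cite{Ti}, and we recall the proof. Otherwise $\partial O=A\sqcup B$ with both parts nonempty and $\dist(A,B)>l$. Consider the mod $2$ cochain which counts the edges from $A$ to $N$. A relator loop crosses between $O$ and its complement an even number of times, and it cannot meet both $A$ and $B$. So the cochain vanishes on relator loops, and hence on all loops. But it is nonzero on a loop which leaves $O$ once through $A$ and returns once through $B$, a contradiction.

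By K\H{o}nig's lemma there is an infinite chain of distinct points of $\partial O$ with steps of length at most $l$. Join consecutive points by geodesics and prepend a path from $1$. This gives a ray $x'$ which stays within bounded distance of $x$ and has a tail at distance greater than $R$ from $x$. Let $x_{a(i)}$ be a point of $x$ nearest to $x'_i$. Then $a(i)\to\infty$, and $|a(i+1)-a(i)|$ is bounded because $x$ is a geodesic. So $x'$ is parallel to $x$.
\end{proof}

\end{document}
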